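# Classical polynomial-time algorithms for XYZ ferromagnets and the EPR\* problem by adaptive localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial randomized approximation scheme (FPRAS) for the partition function of the quantum XYZ ferromagnet on any graph, at any polynomially bounded inverse temperature. This proves the conjecture of Marwaha and Sud that EPR\* is in BPP, and it completes their classification of symmetric two-qubit interactions with positive weights. We also obtain an FPRAS for the eight-vertex model in a new region, and for a class of interacting fermions. All three results follow from one spectral gap theorem. Its proof is a localization in which pairs of bits are pinned to adaptively chosen complex vectors.

## 1. Introduction

### The problem and previous results

Consider the $n$-qubit Hamiltonian

$$H=-\sum_{i<j}\big(J^x_{ij}X_iX_j+J^y_{ij}Y_iY_j+J^z_{ij}Z_iZ_j\big)-\sum_i\big(h^x_iX_i+h^z_iZ_i\big), \tag{1}$$

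with rational coefficients satisfying

$$J^x_{ij}\ge\max\{|J^y_{ij}|,|J^z_{ij}|\},\qquad h^x_i\ge0. \tag{2}$$

These Hamiltonians are stoquastic, and they obey the Lee–Yang theorem of Suzuki and Fisher [SF]. Whether Lee–Yang Hamiltonians are computationally easy was asked in [HMS, WBGL]. The best previous results for (1) are as follows.

* An FPRAS is known for the Ising model [JS], the transverse-field Ising model [Br], and the XY model $J^z=0$ in $Z$-fields [BG].
* Harrow, Mehraban and Soleimanifar [HMS] gave a quasipolynomial algorithm for XXZ ferromagnets in a field. See also [We] for classical ground-state computation based on stability.
* Rayudu and Takahashi [RT], and Bravyi, Gosset, Liu and Wong [BGLW], gave polynomial-time *quantum* algorithms for the ground energy of a class containing (1). The latter paper leaves open both classical algorithms and positive temperature.
* Chen and Liu [CL] gave an FPRAS for the six-vertex model in its disordered region. They deduced one for the EPR model and for bipartite Quantum Max-Cut, proving Conjecture 1 of [MS]. Their approach is through counting common bases of two matroids, a problem also solved in [O1].

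A six-vertex representation needs a conserved particle number, which in (1) means $J^x=J^y$. The general XYZ model has no such symmetry.

This missing case is the last one in a complexity classification. For $K=aXX+bYY+cZZ$ with $a\ge b\ge c$, the *$\{K\}^+$-Hamiltonian problem* asks for the ground energy of $\sum w_{ij}K_{ij}$ to inverse-polynomial precision, where the weights are positive and polynomially bounded. Extending [PM], Marwaha and Sud [MS] classified every case with $a+c>0$. They reduced all other cases to EPR\*, which is the family $K=XX+bYY-ZZ$ with $|b|\le1$. Their Conjecture 2 states that EPR\* is in BPP. It was known for $b=1$ [PM], $b=0$ [BG] and $b=-1$ [CL].

### New results

To *$\varepsilon$-approximate* a number means to compute it within a factor $e^{\pm\varepsilon}$ with probability at least $3/4$. All algorithms below are classical. Running times are also polynomial in the input length, and $0<\varepsilon\le1$.

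**Theorem 1.** *Let $H$ satisfy (1) and (2), and let $W$ be the sum of the absolute values of its coefficients. For rational $\beta>0$, one can $\varepsilon$-approximate $\operatorname{Tr}e^{-\beta H}$ in time $\operatorname{poly}(n,\beta W,1/\varepsilon)$. One can estimate the ground energy to additive error $\varepsilon$ in time $\operatorname{poly}(n,W,1/\varepsilon)$.*

**Corollary 2.** *The $\{K\}^+$-Hamiltonian problem is in (promise) BPP whenever $a+c\le0$. In particular, EPR\* is in BPP.*

The classification of [MS] is therefore unconditional. The problem is QMA-complete if $b+c>0$, NP-complete if $a>b=c=0$, in BPP if $a+c\le0$, and StoqMA-complete otherwise.

The next result concerns the eight-vertex model with weights $a,b,c,d\ge0$ on 4-regular graphs, defined in Section 5. Two regions of weights are relevant:

* $d$-SUM, where $a+d\le b+c$, $\;b+d\le a+c$ and $c+d\le a+b$;
* SQ-SUM, where each of $a^2,b^2,c^2,d^2$ is at most the sum of the other three.

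Cai, Liu, Lu and Yu [CLLY] gave an FPRAS on their intersection. The reduction of Cai and Liu [CaL], together with the FPRAS for perfect matchings [O2], covers SQ-SUM. Chen and Liu [CL] cover the face $d=0$ of $d$-SUM.

**Theorem 3.** *The eight-vertex model has an FPRAS on all of $d$-SUM.*

For example, $(8,5,5,1)$ is an interior point of $d$-SUM lying in none of the earlier regions.

Finally, let $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$ be Majorana operators, that is, anticommuting Hermitian involutions on $\mathbb C^{2^n}$.

**Theorem 4.** *The conclusions of Theorem 1 also hold for*

$$H=i\sum_{j<k}A_{jk}(\xi_j\xi_k-\eta_j\eta_k)-\sum_{j<k}V_{jk}\,\xi_j\xi_k\eta_j\eta_k, \tag{3}$$

*with rational $A_{jk}$ and rational $V_{jk}\ge0$.*

These are sign-free models of the type studied in [LJY, WWLZX]. They include the repulsive spinless $t$–$V$ model at the particle–hole symmetric point, on every bipartite graph. Classical algorithms for Hubbard models with Kramers symmetry [RTPZ] and for conjugate-pair interactions [YZS+] appeared recently. We claim no priority where Theorem 4 overlaps with them.

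### Method

Our argument loosely resembles that of Kuchukova, Vempala and Zhang [KVZ], who extended the negative-fields localization of Chen and Eldan [CE] to continuous space. They decompose a measure by pinnings drawn from a continuum. The decomposition conserves the Dirichlet form, and it loses variance at a rate set by the influence of a pinning. The total loss is exponential in the influence bound, so a merely polynomial influence bound does not suffice.

We create a continuum of pinnings for a discrete problem, and use the added freedom to make the relevant influence *zero*. Our weights are squared moduli of amplitudes, so a pair of bits can be pinned to any vector of $\mathbb C^4$. Given two conditional states, we choose each pinning so that its outcome has the same law under both. The matchgate identities then supply a lower bound on the Dirichlet form that is conserved by every such choice.

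The adaptive basis of Lemma 8 is due to Walgate, Short, Hardy and Vedral [WSHV]. Gupta, He and O'Donnell [GHO] used such bases, with qubit-by-qubit conditioning, to certify quantum states. Comparisons of conditional means also underlie the mixing proofs in [CFJ+, O1]. The new step is Lemma 9.

## 2. Gaussian weights

For $x\in\{0,1\}^m$, let $x^k$ be $x$ with bit $k$ flipped, and put $x^0=x$. Brackets $[\,\cdot\,]$ denote indicators.

Define a linear operator $T_m$ on functions $\Phi:\{0,1\}^m\times\{0,1\}^m\to\mathbb C$ as follows. If $x$ and $y$ differ exactly in positions $k_1<\dots<k_r$, then

$$(T_m\Phi)(x,y)=\sum_{j=1}^r(-1)^{j-1}\Phi(x^{k_j},y^{k_j})-[r\text{ odd}]\,\Phi(x,y). \tag{4}$$

For vectors $\varphi,\psi:\{0,1\}^m\to\mathbb C$, put $B(\varphi,\psi)=T_m(\varphi\otimes\psi)$. This is bilinear.

Call $\psi$ a *Gaussian vector* if $B(\psi,\psi)=0$. Call $w$ a *Gaussian weight* if $w=|\psi|^2$ for some Gaussian vector $\psi$. For $\psi$ supported on strings of one parity, these equations are Valiant's matchgate identities [Va]. The last term of (4) allows mixed parity, as in [Kn].

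We use two properties of $T_m$. First, it is a real symmetric matrix, because flipping a bit in both strings preserves their set of differences. Second, splitting the positions into the first $p$ and the last $q$ gives

$$T_{p+q}=T_p\otimes I+S_p\otimes T_q, \tag{5}$$

where $S_p$ multiplies by $(-1)^{r_1}$ and $r_1$ counts the differences in the first $p$ positions. This is immediate for the sum in (4). For the last term it is the identity
$$[r_1+r_2\text{ odd}]=[r_1\text{ odd}]+(-1)^{r_1}[r_2\text{ odd}].$$

**Lemma 5.**

**(a)** *Every vector on at most two bits is Gaussian. There is a bijection $(a,b)\mapsto(x,y)$ of the ordered pairs of distinct elements of $\{0,1\}^2$ such that, for all two-bit vectors $\varphi,\psi$,*
$$B(\varphi,\psi)(x,y)=\pm\big(\varphi(a)\psi(b)-\varphi(b)\psi(a)\big).$$

**(b)** *A tensor product of Gaussian vectors is Gaussian.*

**(c)** *Let $\nu$ be Gaussian on $q$ bits. For a vector $\varphi$ on $p+q$ bits, put $\varphi_\nu(x)=\sum_u\nu(u)\varphi(x,u)$. Then, for all $\varphi,\psi$,*
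$$B(\varphi_\nu,\psi_\nu)(x,y)=\sum_{u,v}\nu(u)\nu(v)\,B(\varphi,\psi)\big((x,u),(y,v)\big).$$

**(d)** *Gaussian weights are closed under products on disjoint sets of bits, permuting the bits, and fixing the values of some bits.*

*Proof.* (a) If $x,y$ differ in one position, then
$$B(\varphi,\psi)(x,y)=\varphi(y)\psi(x)-\varphi(x)\psi(y).$$
If $m=2$ and they differ in both positions, then
$$B(\varphi,\psi)(x,y)=\varphi(x^1)\psi(x^2)-\varphi(x^2)\psi(x^1).$$
Both expressions vanish when $\varphi=\psi$. Take $(x,y)=(a,b)$ if $a,b$ differ in one position, and $(x,y)=(a^1,b^1)$ otherwise.

(b) Both terms of (5) annihilate the square of the tensor product.

(c) Apply (5) to $\varphi\otimes\psi$ and pair the result with $\nu\otimes\nu$ in the variables $(u,v)$. The second term vanishes, because $T_q$ is symmetric and $T_q(\nu\otimes\nu)=0$. The first term gives $B(\varphi_\nu,\psi_\nu)$.

(d) Products are covered by (b).

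For permutations, let $\pi$ swap two bits, and put $s(x)=(-1)^{x_1x_2}$ and $(R\varphi)(x)=s(x)\varphi(\pi x)$. The two formulas in (a) give
$$B(R\varphi,R\psi)(x,y)=s(x)s(y)\,B(\varphi,\psi)(\pi x,\pi y).$$
For the second formula, use $s(x^1)s(x^2)=-s(x)s(y)$. Thus $R\otimes R$ commutes with $T_2$. It also commutes with $S_2$. By (5), applying $R$ to any two adjacent bits preserves Gaussian vectors. On weights, this operation is an adjacent transposition.

To fix bits, move them to the end and apply (c) with $\nu$ a standard basis vector. Such a vector is Gaussian by (a) and (b). ∎

**Lemma 6.** *Let $f:\{0,1\}^4\to[0,\infty)$ vanish on strings of odd weight and be invariant under complementing all four bits. Let $f_0,f_1,f_2,f_3$ be its values at $0000$, $1100$, $1010$, $1001$. If each $f_j$ is at most the sum of the other three, then $f$ is a Gaussian weight.*

*Proof.* The $f_j$ are the side lengths of a possibly degenerate plane quadrilateral. Hence there are $p_j\in\mathbb C$ with $|p_j|=f_j$ and $p_0-p_1+p_2-p_3=0$.

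Let $\psi$ equal a fixed square root of $p_j$ on the $j$th listed string and on its complement, and let it vanish on odd strings. Then $|\psi|^2=f$.

Every term of $B(\psi,\psi)(x,y)$ vanishes unless $x$ and $y$ are both odd. In that case $r\in\{0,2,4\}$. For $r=0$ there are no terms, and for $r=2$ the two terms cancel. For $r=4$ the sum is $\pm(p_0-p_1+p_2-p_3)=0$. ∎

## 3. The spectral gap

A *paired model* consists of:

* $m=2N$ bits, partitioned into $N$ blocks of two;
* a nonzero Gaussian weight $w$ on $\{0,1\}^m$;
* for each block $e$, a function $g_e:\{0,1\}^2\to(0,\infty)$ with $\max g_e\le\kappa\min g_e$.

By Lemma 5(d), we may assume that the blocks are consecutive. Write $\sigma_{[e]}$ for block $e$ of a string $\sigma$, and put
$$G(\sigma)=\prod_e g_e(\sigma_{[e]}),\qquad \mathcal Z=\sum_\sigma w(\sigma)G(\sigma),\qquad \mu=wG/\mathcal Z.$$

Consider the following Markov chain on the support of $\mu$. From $\tau$, choose $k\in\{0,\dots,m\}$ uniformly and put $\sigma=\tau^k$. Then move to a sample from $\mu$ conditioned on the Hamming ball $\mathcal B(\sigma)=\{\sigma^0,\dots,\sigma^m\}$.

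Its transition matrix $P$ is reversible, and
$$\langle F,PF\rangle_\mu=\frac1{m+1}\sum_\sigma\mu(\mathcal B(\sigma))\,\mathbb E_\mu[F\mid\mathcal B(\sigma)]^2.$$
So $P$ is positive semidefinite. Its Dirichlet form is $\mathcal D_\mu(F)/(m+1)$, where
$$\mathcal D_\mu(F)=\sum_{\sigma\in\{0,1\}^m}\ \min_{c\in\mathbb R}\ \sum_{k=0}^m\mu(\sigma^k)\big(F(\sigma^k)-c\big)^2. \tag{6}$$

**Theorem 7.** *For every paired model and every $F:\{0,1\}^m\to\mathbb R$,*
$$\operatorname{Var}_\mu F\le\tfrac12N(m+1)\kappa^4\,\mathcal D_\mu(F).$$
*Hence the chain has spectral gap at least $2/\big(N(2N+1)^2\kappa^4\big)$.*

The bound does not depend on $w$. The chain uses only values of $w$ and $g_e$. The amplitudes and adaptive bases below occur only in its analysis.

### Pinnings with zero influence

**Lemma 8** ([WSHV]). *Let $A$ be a Hermitian operator of trace zero on $(\mathbb C^4)^{\otimes q}$. There is an orthonormal basis of product vectors $\omega=\omega_1\otimes\dots\otimes\omega_q$ such that $\langle\omega,A\omega\rangle=0$ for every $\omega$ in the basis.*

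*Proof.* The case $q=0$ is trivial. For $q\ge1$, let $A_1$ be the partial trace of $A$ over all factors except the first. Let $v_0,\dots,v_3$ be an orthonormal eigenbasis of $A_1$.

The vectors $u_j=\frac12\sum_l i^{jl}v_l$, for $0\le j\le3$, are orthonormal and satisfy $\langle u_j,A_1u_j\rangle=\frac14\operatorname{Tr}A=0$. Therefore the compression of $A$ to each subspace $u_j\otimes(\mathbb C^4)^{\otimes(q-1)}$ has trace zero. Apply induction in each of these four subspaces. ∎

### Comparing two conditional means

Fix real functions $F$ and $c$ on $\{0,1\}^m$. Write a string as $(a,u)$, where $a$ is its first block. Let $g(u)$ be the product of the $g_e$ over the other blocks. Define
$$z_a=\sum_u g(u)w(a,u),\qquad F_a=\frac1{z_a}\sum_u g(u)w(a,u)F(a,u)\quad(\text{if }z_a>0).$$
For $x,y\in\{0,1\}^2$, define
$$E_x=\sum_{\sigma=(x,u)}g(u)\sum_{k=0}^m w(\sigma^k)\big(F(\sigma^k)-c(\sigma)\big)^2,\qquad
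Q_y=\sum_{\tau=(y,v)}g(v)\sum_{k=0}^m w(\tau^k).$$

**Lemma 9.** *Let $a\ne b$ satisfy $z_a,z_b>0$, and let $(x,y)$ correspond to $(a,b)$ as in Lemma 5(a). Then*
$$z_az_b(F_a-F_b)^2\le E_xQ_y.$$

*Proof.* Write $w=|\psi|^2$ with $\psi$ Gaussian, and put $\varphi=F\psi$.

**Step 1: localize.** The functions
$$u\mapsto\sqrt{g(u)/z_a}\;\psi(a,u),\qquad u\mapsto\sqrt{g(u)/z_b}\;\psi(b,u)$$
are unit vectors in $(\mathbb C^4)^{\otimes(N-1)}$. Apply Lemma 8 to the difference of their rank-one projections.

For each basis vector $\omega$, put $\nu(u)=\overline{\omega(u)}\sqrt{g(u)}$. Each $\nu$ is a tensor product of two-bit vectors, so it is Gaussian by Lemma 5(a) and (b).

Write $\nu\cdot\chi=\sum_u\nu(u)\chi(u)$. Parseval's identity gives, for all $\chi,\chi'$,
$$\sum_\nu\overline{(\nu\cdot\chi)}\,(\nu\cdot\chi')=\sum_u g(u)\overline{\chi(u)}\chi'(u). \tag{7}$$
The choice of basis gives, for every $\nu$,
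$$p_\nu:=\frac{|\psi_\nu(a)|^2}{z_a}=\frac{|\psi_\nu(b)|^2}{z_b}. \tag{8}$$

**Step 2: express the difference by determinants.** By (7), $F_a=z_a^{-1}\sum_\nu\overline{\psi_\nu(a)}\varphi_\nu(a)$, and likewise for $b$. Using (8),
$$F_a-F_b=\sum_{\nu:\,p_\nu>0}p_\nu\left(\frac{\varphi_\nu(a)}{\psi_\nu(a)}-\frac{\varphi_\nu(b)}{\psi_\nu(b)}\right).$$
Also $|\psi_\nu(a)\psi_\nu(b)|=p_\nu\sqrt{z_az_b}$. With Lemma 5(a), this gives
$$\sqrt{z_az_b}\,|F_a-F_b|\le\sum_\nu\big|\varphi_\nu(a)\psi_\nu(b)-\varphi_\nu(b)\psi_\nu(a)\big|
=\sum_\nu\big|B(\varphi_\nu,\psi_\nu)(x,y)\big|. \tag{9}$$

**Step 3: bound the determinants by the energy.** Since $B(\psi,\psi)=0$, we may subtract any constant from $F$ when evaluating $B(F\psi,\psi)$ at a given pair $(\sigma,\tau)$. We subtract $c(\sigma)$.

To factor the result, let $\sigma_0\in\{0,1\}$ denote the parity of $\sigma$. Put $\chi_0(\sigma)=i$, and put $\chi_k(\sigma)=(-1)^{\sigma_1+\dots+\sigma_{k-1}}$ for $k\ge1$. Then (4) reads
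$$B(\varphi,\psi)(\sigma,\tau)=\sum_{k=0}^m[\sigma_k\ne\tau_k]\,\chi_k(\sigma)\chi_k(\tau)\big(F(\sigma^k)-c(\sigma)\big)\psi(\sigma^k)\psi(\tau^k).$$
The term $k=0$ is the last term of (4).

For $\sigma=(x,u)$, $\tau=(y,v)$, $0\le k\le m$ and $s\in\{0,1\}$, set
$$L_{k,s}(u)=[\sigma_k=s]\,\chi_k(\sigma)\big(F(\sigma^k)-c(\sigma)\big)\psi(\sigma^k),$$
$$R_{k,s}(v)=[\tau_k\ne s]\,\chi_k(\tau)\psi(\tau^k).$$
Then $B(\varphi,\psi)(\sigma,\tau)=\sum_{k,s}L_{k,s}(u)R_{k,s}(v)$. Since $\nu$ is Gaussian, Lemma 5(c) gives
$$B(\varphi_\nu,\psi_\nu)(x,y)=\sum_{k,s}(\nu\cdot L_{k,s})(\nu\cdot R_{k,s}).$$

By (7), whichever basis was chosen in Step 1,
$$\sum_{\nu,k,s}|\nu\cdot L_{k,s}|^2=E_x,\qquad\sum_{\nu,k,s}|\nu\cdot R_{k,s}|^2=Q_y.$$
Cauchy–Schwarz now bounds the right side of (9) by $\sqrt{E_xQ_y}$. ∎

### Proof of Theorem 7

Let $c(\sigma)$ attain the minimum in (6). Since $G(\sigma)\le\kappa G(\sigma^k)$ for all $k$,
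$$\sum_xg_1(x)E_x\le\kappa\mathcal Z\,\mathcal D_\mu(F),\qquad\sum_yg_1(y)Q_y\le\kappa(m+1)\mathcal Z.$$

The first block equals $a$ with probability $g_1(a)z_a/\mathcal Z$, and the conditional mean of $F$ is then $F_a$. We have $g_1(a)g_1(b)\le\kappa^2g_1(x)g_1(y)$, and $(a,b)\mapsto(x,y)$ is injective. Summing over values of positive probability and applying Lemma 9,

$$\begin{aligned}
\operatorname{Var}\mathbb E[F\mid\sigma_{[1]}]
&=\frac1{2\mathcal Z^2}\sum_{a\ne b}g_1(a)g_1(b)\,z_az_b(F_a-F_b)^2\\
&\le\frac{\kappa^2}{2\mathcal Z^2}\sum_{x,y}g_1(x)E_x\,g_1(y)Q_y
\ \le\ \tfrac12(m+1)\kappa^4\,\mathcal D_\mu(F).
\end{aligned} \tag{10}$$

This proves the theorem for $N=1$. For $N>1$, each conditional law $\mu^a$ of the remaining blocks is a paired model, by Lemma 5(d). A Hamming ball in a subcube is contained in the full ball with the same centre. Hence
$$\sum_a\mu(\sigma_{[1]}=a)\,\mathcal D_{\mu^a}\big(F(a,\cdot)\big)\le\mathcal D_\mu(F).$$
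By induction,
$$\mathbb E\operatorname{Var}[F\mid\sigma_{[1]}]\le\tfrac12(N-1)(m+1)\kappa^4\,\mathcal D_\mu(F).$$
Adding (10) proves the theorem. ∎

**Corollary 10.** *Suppose $w$ and the $g_e$ take rational values computable in time $\ell$, and a string with $w>0$ is given. Then $\mathcal Z$ can be $\varepsilon$-approximated in time $\operatorname{poly}(N,\kappa,\ell,1/\varepsilon)$.*

*Proof.* Every nonzero value of $\mu$ is at least $2^{-\operatorname{poly}(N,\ell)}$. After $t$ steps from $\sigma$, the total variation distance to $\mu$ is at most $\mu(\sigma)^{-1/2}e^{-t\cdot\mathrm{gap}}$. So we can sample from $\mu$ with exponentially small error in polynomial time.

We use the standard reduction from counting to sampling [JVV]. Estimate the four probabilities of the first block to additive error $\varepsilon/(100N)$, with failure probability at most $1/(10N)$. Fix the block to its most frequent value. This value has probability at least $1/5$, so its estimate has relative error at most $\varepsilon/(20N)$.

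Recurse on the conditional paired model, starting from one of the samples having that value. After $N$ rounds we have a string $\sigma^*$ and an $e^{\pm\varepsilon}$ estimate of $\mu(\sigma^*)$. Finally, $\mathcal Z=w(\sigma^*)G(\sigma^*)/\mu(\sigma^*)$. ∎

## 4. The XYZ model

We first record a product formula with multiplicative error.

**Lemma 11.** *Let $K_1,\dots,K_p$ be Hermitian matrices with sum $K_*$, and suppose $\sum_j\|K_j\|\le\Lambda$, where $\Lambda\ge1$. Put $M=\lceil4\Lambda^2/\varepsilon\rceil$ and $\Pi=\prod_{j=1}^p\big(I+K_j/(2M)\big)$. Then $\operatorname{Tr}(\Pi\Pi^*)^M$ is within a factor $e^{\pm\varepsilon}$ of $\operatorname{Tr}e^{K_*}$.*

*Proof.* Put $\rho=\Lambda/M\le1/4$. Expanding the product and the exponential shows that $\Pi\Pi^*$ and $e^{K_*/M}$ both lie within $e^\rho-1-\rho\le\rho^2$ of $I+K_*/M$ in operator norm.

Both matrices are Hermitian. By Weyl's inequality, their ordered eigenvalues differ by at most $2\rho^2$. The eigenvalues of $e^{K_*/M}$ are at least $2/3$. So the ratios of corresponding eigenvalues lie in $[1-3\rho^2,1+3\rho^2]\subseteq[e^{-4\rho^2},e^{4\rho^2}]$. Take $M$th powers and sum, using $4M\rho^2\le\varepsilon$. ∎

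*Proof of Theorem 1.* Write $-\beta H$ as a sum of *main terms*: one for every qubit and one for every pair of qubits, including terms that are zero.

List the main terms in any order. Immediately before and immediately after each one, insert a term $\theta X_i$ for each qubit $i$ belonging to it, where $\theta=\varepsilon/(2n^2)$. There are $2n^2$ inserted terms, so the sum $K_*$ of the whole list satisfies $\|K_*+\beta H\|\le\varepsilon$.

Apply Lemma 11 with $\Lambda=\beta W+1$. Together with Weyl's inequality, it shows that $\operatorname{Tr}(\Pi\Pi^*)^M$ is within a factor $e^{\pm2\varepsilon}$ of $\operatorname{Tr}e^{-\beta H}$. We now express this trace as a paired model. Put $\delta=\beta/(2M)$ and $t=\theta/(2M)$, and note that $\delta W\le1/8$.

*Blocks.* Call the factors of $(\Pi\Pi^*)^M$ that come from main terms *gates*. Give each gate an input bit and an output bit for each of its qubits.

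On each qubit, exactly two factors $I+tX$ lie between cyclically consecutive gates. Make the two gate bits on either side of these factors a block. Its function $g_e$ is given by the entries of
$$(I+tX)^2=\begin{pmatrix}1+t^2&2t\\2t&1+t^2\end{pmatrix}.$$
There are $N=2Mn^2$ blocks, and we may take $\kappa=1/t$. Expanding the trace in the computational basis gives
$$\operatorname{Tr}(\Pi\Pi^*)^M=\sum_\sigma w(\sigma)G(\sigma),$$
where $w(\sigma)$ is the product of the selected matrix entries of the gates. Distinct gates use disjoint sets of bits.

*Gates.* A one-qubit gate $I+\delta(h^xX+h^zZ)$ has nonnegative entries. It is a Gaussian weight by Lemma 5(a).

A two-qubit gate is
$$\begin{pmatrix}
1+\delta J^z&0&0&\delta(J^x-J^y)\\
0&1-\delta J^z&\delta(J^x+J^y)&0\\
0&\delta(J^x+J^y)&1-\delta J^z&0\\
\delta(J^x-J^y)&0&0&1+\delta J^z
\end{pmatrix}.$$
As a function of four bits, it has even support and is invariant under complementation. Its four values $1\pm\delta J^z$ and $\delta(J^x\pm J^y)$ are nonnegative by (2).

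Each of the last two values is at most 2, which is the sum of the first two. The other two conditions of Lemma 6 read
$$1\pm\delta J^z\le1\mp\delta J^z+2\delta J^x,$$
which is exactly $|J^z|\le J^x$. So this gate is a Gaussian weight.

By Lemma 5(d), $w$ is a Gaussian weight. It is positive at the all-zero string. Corollary 10, after rescaling $\varepsilon$, proves the first assertion.

The ground energy $E_0$ satisfies
$$E_0-\frac{n\ln2}{\beta}\le-\frac1\beta\ln\operatorname{Tr}e^{-\beta H}\le E_0.$$
Taking $\beta=2(n+1)/\varepsilon$ and approximating the trace within a factor $e$ proves the second assertion. ∎

*Proof of Corollary 2.* If $a\ge b\ge c$ and $a+c\le0$, then $c\le b\le a\le-c$. Hence $|a|,|b|\le-c$.

Conjugating every qubit by the Hadamard gate turns $K$ into $cXX+bYY+aZZ$. The Hamiltonian then has the form (1), with $(J^x_{ij},J^y_{ij},J^z_{ij})=-w_{ij}(c,b,a)$, and (2) holds. Coefficients can be rounded to rationals while preserving (2), by rounding $J^x$ upward and the others toward zero. Apply Theorem 1. ∎

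## 5. The eight-vertex model

Take a 4-regular graph with edge set $E$, with the four half-edges at each vertex ordered. Let $f$ be the complementation-invariant function with even support whose values at $0000$, $1100$, $1010$, $1001$ are $d,a,b,c$.

Put a bit on each half-edge, and let $w$ be the product of $f$ over the vertices. For $S\subseteq E$, let $\mathcal Z_S$ be the total weight of assignments in which the two bits of an edge agree exactly when that edge is in $S$. The eight-vertex partition function is $\mathcal Z_\varnothing$.

*Proof of Theorem 3.* We may assume $f\ne0$. In $d$-SUM, each of $a,b,c$ is at most the sum of the other two. Adding the first two defining inequalities gives $d\le c$. Thus Lemma 6 applies, and $w$ is a Gaussian weight.

Take the edges as blocks, with $g_e=1$ on unequal bits and $g_e=t:=\varepsilon/|E|$ on equal bits. A string with $w>0$ can be chosen separately at each vertex. Corollary 10 therefore approximates
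$$\mathcal Z=\sum_St^{|S|}\mathcal Z_S$$
in polynomial time.

It remains to compare $\mathcal Z$ with $\mathcal Z_\varnothing$. We use the holographic transformation of [CaL]. For bits $x,y$,
$$[x\ne y]=\tfrac12\sum_{s\in\{0,1\}}i^s(-1)^{sx}\cdot i^s(-1)^{sy}.$$
The indicator $[x=y]$ is the same sum with an extra factor $(-1)^s$. Hence
$$\mathcal Z_S=2^{-|E|}\sum_{s\in\{0,1\}^E}(-1)^{\sum_{e\in S}s_e}\prod_v\widehat f(s|_v),
\qquad\widehat f(s)=i^{|s|}\sum_x(-1)^{s\cdot x}f(x).$$

The function $\widehat f$ vanishes when $|s|$ is odd, and equals $2(a+b+c+d)$ when $|s|\in\{0,4\}$. When $|s|=2$, its values are
$$2(b+c-a-d),\qquad2(a+c-b-d),\qquad2(a+b-c-d).$$
All of these are nonnegative in $d$-SUM. So $\mathcal Z_S\le\mathcal Z_\varnothing$ for every $S$, and
$$\mathcal Z_\varnothing\le\mathcal Z\le(1+t)^{|E|}\mathcal Z_\varnothing\le e^\varepsilon\mathcal Z_\varnothing. \qquad∎$$

## 6. Interacting fermions

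For a skew-symmetric complex matrix $C$ and a bit string $y$, let $C[y]$ be the principal submatrix selected by $y$. Pfaffians of odd order are zero. We use the Pfaffian exchange identity [DW]: if $x,y$ have odd weight and differ exactly at $k_1<\dots<k_r$, then
$$\sum_{j=1}^r(-1)^j\operatorname{Pf}C[x^{k_j}]\operatorname{Pf}C[y^{k_j}]=0.$$
For other parities of $x$ and $y$, every term of (4) vanishes. Thus $y\mapsto\operatorname{Pf}C[y]$ is a Gaussian vector.

*Proof of Theorem 4.* Adding an unused pair of Majorana operators doubles the trace, so assume $n$ is even.

Choose anticommuting Hermitian involutions $\gamma_1,\dots,\gamma_n,\Gamma$ of dimension $2^{n/2}$. Represent $\xi_j=\gamma_j\otimes I$ and $\eta_j=\Gamma\otimes\bar\gamma_j$, where the bar is entrywise conjugation. With $q_{jk}=i\gamma_j\gamma_k$,
$$H=\sum_{j<k}\Big(A_{jk}\,(q_{jk}\otimes I+I\otimes\bar q_{jk})-V_{jk}\,q_{jk}\otimes\bar q_{jk}\Big).$$

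Put $\theta=\varepsilon/(2n^2)$. For each pair $j<k$, list consecutively the three Hermitian terms
$$-\beta A_{jk}\,q_{jk}\otimes I,\qquad-\beta A_{jk}\,I\otimes\bar q_{jk},$$
$$(\beta V_{jk}+\theta)\,q_{jk}\otimes\bar q_{jk}+\theta\,\gamma_j\otimes\bar\gamma_j+\theta\,\gamma_k\otimes\bar\gamma_k.$$
The sum of the list is within $\varepsilon$ of $-\beta H$ in norm. By Lemma 11 with $\Lambda=2\beta W+1$, it suffices to approximate $\operatorname{Tr}(\Pi\Pi^*)^M$.

Put $\delta=\beta/(2M)$ and $t=\theta/(2M)$. The first two factors belonging to a pair multiply to $U\otimes\bar U$, where
$$U=I-\delta A_{jk}q_{jk}=\gamma_j(\gamma_j-i\delta A_{jk}\gamma_k).$$
The third factor equals $\sum_{s\in\{0,1\}^2}g_e(s)\,O_s\otimes\bar O_s$, where $O_s=\gamma_j^{s_1}\gamma_k^{s_2}$ and
$$g_e(00)=1,\qquad g_e(01)=g_e(10)=t,\qquad g_e(11)=t+\delta V_{jk}.$$
All these values lie in $[t,1]$.

Assign one block to each occurrence of a third factor. Then
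$$\operatorname{Tr}(\Pi\Pi^*)^M=\sum_\sigma G(\sigma)\,|\operatorname{Tr}O(\sigma)|^2,$$
where $O(\sigma)$ is the ordered product of the matrices $U$ and the selected matrices $O_s$.

It remains to check the hypotheses of Corollary 10 for $w(\sigma)=|\operatorname{Tr}O(\sigma)|^2$. When all bits are 1, the product $O(\sigma)$ has the form $\lambda_1\cdots\lambda_r$, with each $\lambda_p$ a linear combination of the $\gamma_j$. Define a skew-symmetric matrix $C$ by $\lambda_p\lambda_q+\lambda_q\lambda_p=2C_{pq}I$ for $p<q$. Wick's formula states that
$$\operatorname{Tr}\big(\lambda_1^{y_1}\cdots\lambda_r^{y_r}\big)=2^{n/2}\operatorname{Pf}C[y].$$
Indeed, an odd product is traceless, as conjugation by $\Gamma$ shows. For an even product, anticommuting the first factor to the end and using cyclicity gives the row expansion of the Pfaffian.

So $w$ is obtained from the Gaussian weight $2^n|\operatorname{Pf}C[y]|^2$ by fixing to 1 the bits belonging to the matrices $U$. It is Gaussian by Lemma 5(d).

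The entries of $C$ lie in $\mathbb Q(i)$, so $w$ is rational and can be computed exactly in polynomial time. Finally, $O(0)=(U_0U_0^*)^M$, where $U_0$ is the product of one round of the invertible Hermitian matrices $U$. Hence $w(0)>0$.

Corollary 10 applies with $\kappa=1/t$. The ground energy follows as in Theorem 1. ∎

To obtain the $t$–$V$ model, put $c_j=(\xi_j+i\eta_j)/2$ on one side of a bipartite graph and $c_k=(\eta_k+i\xi_k)/2$ on the other. For an edge $jk$,
$$c_j^*c_k+c_k^*c_j=\tfrac i2(\xi_j\xi_k-\eta_j\eta_k),\qquad
\big(c_j^*c_j-\tfrac12\big)\big(c_k^*c_k-\tfrac12\big)=-\tfrac14\xi_j\xi_k\eta_j\eta_k.$$
Thus arbitrary real hoppings and repulsive interactions of this form give a Hamiltonian (3).

## 7. Scope

The running times are large polynomials, and we have not optimized them. Theorem 1 does not cover the Suzuki–Fisher Hamiltonians with a sign problem that the quantum algorithms of [RT, BGLW] handle. Theorem 7 needs polynomially bounded $\kappa$ to give rapid mixing, so it does not handle arbitrary hard constraints on blocks. In particular, we do not settle the disordered eight-vertex model outside the union of $d$-SUM and SQ-SUM.
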